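\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\bS}{{\mathbf{S}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cQ}{{\mathcal{Q}}}
\newcommand{\cent}{\operatorname{C}}
\newcommand{\norm}{\operatorname{N}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\Op}{\operatorname{O}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Irrl}{\Irr_{\ell'}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
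\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\tw}[1]{{}^{#1}\!}
\newcommand{\wt}{\widetilde}
\let\eps=\epsilon
\let\la=\lambda
\let\Om=\Omega
\let\tht=\theta
\let\vhi=\varphi

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{conjA}[thmA]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Strong Picky Conjecture]{The Strong Picky Conjecture for groups\\
 with abelian Sylow subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong form of Moret\'o's Picky Conjecture for every finite group
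with abelian Sylow $\ell$-subgroups and every prime $\ell$: one McKay bijection
preserves, up to sign, the character values at all picky elements. As a
consequence, the strong form holds unconditionally for quasi-simple groups of
Lie type at all odd non-defining primes. We reduce the statement to a refinement
of the inductive McKay condition and verify that refinement using the
classification of finite simple groups.
\end{abstract}


\maketitle

\section{Introduction}

The McKay Conjecture, now a theorem of Cabanes and Sp\"ath \cite{CS24}, compares
the irreducible characters of a finite group with those of a Sylow normaliser by
means of their degrees. Moret\'o has predicted that the comparison extends to
character values at suitable elements. We show that this is so whenever the
Sylow subgroups are abelian.

Fix a prime $\ell$. An $\ell$-element $x$ of a finite group $G$ is called
\emph{picky} if exactly one Sylow $\ell$-subgroup contains it. Write
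$\Irr^x(G)$ for the set of $\chi\in\Irr(G)$ with $\chi(x)\ne0$, and $\Irrl(G)$
for the set of irreducible characters of degree prime to $\ell$.

\begin{conjA}[Picky Conjecture, {\cite[Conj.~A]{Mo26}}]   \label{conj}
 If $P$ is a Sylow $\ell$-subgroup of $G$ and $x\in P$ is picky, then some
 bijection $f\colon\Irr^x(G)\to\Irr^x(\norm_G(P))$ satisfies
 $$\chi(1)_\ell=f(\chi)(1)_\ell\quad\text{and}\quad
   \QQ(\chi(x))=\QQ(f(\chi)(x))\qquad\text{for all }\chi\in\Irr^x(G).$$
\end{conjA}

The \emph{Strong Picky Conjecture} replaces the equality of fields by
$\chi(x)=\pm f(\chi)(x)$. The \emph{global} versions \cite[Conj.~2.5]{Mo26} ask
for one bijection that serves all picky elements of $P$. Some restriction on $P$
is necessary. The strong form fails for the Suzuki groups at $\ell=2$
\cite[\S3]{Mo26}, and as reported in \cite[\S1]{MS25}, Rossi has announced a
counterexample to Conjecture~\ref{conj} itself with $P$ non-abelian.

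The strong form is known for $\ell$-solvable groups with $\ell$ odd
(Moret\'o--Navarro--Rizo \cite{MNR}; see also Souza \cite{So26}), for symmetric
groups (Mart\'inez Madrid \cite{MM25}) and for cyclic $P$ (Rizo, see
\cite[Lemma~2.3]{MS25}). Breuer settled the sporadic simple groups and Moret\'o
the simple groups with non-cyclic trivial intersection Sylow subgroups
\cite[Thm~2.7 and \S3]{Mo26}. The closest earlier work is that of Malle and
Schaeffer Fry \cite{MS25}, building on \cite{Ma25}. They proved
Conjecture~\ref{conj} for quasi-simple groups of Lie type in non-defining
characteristic, where $P$ is abelian as soon as $\ell\ge5$ and picky elements
exist. They obtained the strong form for $\ell=2$ and for Sylow tori belonging to
regular numbers. In general they obtained it under two hypotheses: that Jordan
decomposition commutes with Lusztig induction, and a conjecture of
Cabanes--Enguehard.

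We remove these hypotheses and pass from groups of Lie type to arbitrary finite
groups.

\begin{thmA}   \label{thm:main}
 Let $\ell$ be any prime and $G$ a finite group with an abelian Sylow
 $\ell$-subgroup $P$. Then there are a bijection
 $f\colon\Irrl(G)\to\Irr(\norm_G(P))$ and signs $\eps_\chi$ such that
 $$\chi(x)=\eps_\chi\,f(\chi)(x)\qquad
   \text{for all $\chi\in\Irrl(G)$ and all picky $x\in P$.}$$
 In particular, the global Strong Picky Conjecture holds for $G$ and $\ell$.
\end{thmA}

Combined with the computations for $\ell=3$ in \cite{MS25}, this gives:

\begin{corA}   \label{cor:Lie}
 Let $H$ be quasi-simple with $H/\Z(H)$ of Lie type in characteristic~$p$. Then
 the Strong Picky Conjecture holds for $H$ at every odd prime $\ell\ne p$.
\end{corA}

To prove Theorem~\ref{thm:main} we add a requirement on values to the inductive
McKay condition of Isaacs--Malle--Navarro \cite{IMN07}, and call a simple group
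\emph{good} if it meets the resulting condition (Definition~\ref{def:good}).

\begin{thmA}   \label{thm:good}
 Let $S$ be a non-abelian simple group whose Sylow $\ell$-subgroups are abelian
 and non-trivial. If $S$ has a picky $\ell$-element, then $S$ is good for~$\ell$.
\end{thmA}

The proof relies on the classification and on the equivariant bijections of
Cabanes--Sp\"ath and Koshitani--Sp\"ath. We do not address the more general
subnormaliser conjecture \cite[Conj.~B]{Mo26}, which concerns elements that are
not picky.

Section~\ref{sec:red} reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:good}.
Groups of Lie type in non-defining characteristic are the subject of
Section~\ref{sec:Lie}, trivial intersection Sylow subgroups that of
Section~\ref{sec:TI}, and alternating groups that of Section~\ref{sec:alt}. In
Section~\ref{sec:end} we deal with the remaining groups and conclude the proofs.

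\section{Reduction to quasi-simple groups}   \label{sec:red}

\subsection{The setting}
Let $G$ have an abelian Sylow $\ell$-subgroup $P$ and put $N:=\norm_G(P)$. All
irreducible characters of $N$ have $\ell'$-degree. The Sylow $\ell$-subgroups
containing $x\in P$ are those of $\cent_G(x)$, so $x$ is picky if and only if
$\cent_G(x)\le N$. Let $\Pi(G)$ be the $N$-stable set of picky elements in $P$.
Its elements remain picky in every subgroup containing $P$, and in every quotient
by a normal $\ell'$-subgroup.

For class functions $\alpha,\beta$ of subgroups containing $P$ we write
$\alpha\approx\beta$ if there is one sign $\eps$ with $\alpha(x)=\eps\beta(x)$
for all $x\in\Pi(G)$. Any character satisfies
\begin{equation}   \label{eq:cong}
 \chi(x)\equiv\chi(1)\pmod{\mathfrak l}\qquad(x\in P),
\end{equation}
where $\mathfrak l$ is a prime ideal of algebraic integers above $\ell$. Hence
characters of $\ell'$-degree do not vanish on $P$. If $\ell$ is odd, two such
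characters satisfy $\alpha\approx\beta$ as soon as $\alpha(x)=\pm\beta(x)$ for
each $x\in\Pi(G)$ separately.

\begin{lem}   \label{lem:ind}
 Let $P\le U\le G$ and $N\le M\le G$. If $\alpha$ and $\beta$ are class functions
 of $U$ and $U\cap M$ with $\alpha\approx\beta$, then $\alpha^G\approx\beta^M$.
\end{lem}

\begin{proof}
Let $x\in\Pi(G)$. If $x\in gUg^{-1}$, then $x$ lies in a Sylow $\ell$-subgroup of
$gUg^{-1}$, which must be $P$. So $g\in NU$. Hence
$\alpha^G(x)=\sum_n\alpha(x^n)$, where $n$ runs over a left transversal of
$N\cap U$ in $N$. The same formula holds for $\beta^M(x)$.
\end{proof}

We use the relation $\ge_c$ between character triples
\cite[Def.~10.14]{Na18}. Let $K\unlhd G=KH$ and $\cent_G(K)\le H$, and let
$\vhi\in\Irr(K)$ and $\vhi'\in\Irr(K\cap H)$ be invariant in $G$ and $H$
respectively. Then $(G,K,\vhi)\ge_c(H,K\cap H,\vhi')$ means that there are
projective representations $\cP$ of $G$ and $\cP'$ of $H$, associated with $\vhi$
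and $\vhi'$, which have the same factor set on $G/K\cong H/(K\cap H)$ and
represent each element of $\cent_G(K)$ by the same scalar.

\begin{defn}   \label{def:good}
 Let $S$ be a non-abelian simple group with non-trivial abelian Sylow
 $\ell$-subgroups. Let $X$ be its universal $\ell'$-covering group, $P$ a Sylow
 $\ell$-subgroup of $X$ and $N=\norm_X(P)$. Let $A\le\Aut(X)_P$ be an
 $\ell'$-group. For $\chi\in\Irr(X)$ and $\psi\in\Irr(N)$ write $\chi\sim\psi$ if
 $$A_\chi=A_\psi\quad\text{and}\quad
   (X\rtimes A_\chi,X,\chi)\ge_c(N\rtimes A_\chi,N,\psi).$$
 A bijection $\Om$ between $A$-stable subsets of $\Irr(X)$ and $\Irr(N)$ is
 \emph{admissible} if it is $A$-equivariant and $\chi\sim\Om(\chi)$ for all
 $\chi$. We call $S$ \emph{good} if for every $A$ there is an admissible
 bijection $\Om\colon\Irrl(X)\to\Irr(N)$ with $\chi\approx\Om(\chi)$ for
 all~$\chi$.
\end{defn}

Admissible bijections preserve central characters. It is well known that if
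$\Out(S)$ is cyclic, then conversely every equivariant bijection preserving
central characters is admissible (see \cite[\S1]{CS24}). The inductive McKay
condition gives:

\begin{thm}[{\cite[Thm~B]{CS24}}]   \label{thm:iMK}
 An admissible bijection $\Irrl(X)\to\Irr(N)$ always exists.
\end{thm}

\subsection{Normal $\ell'$-subgroups}
Suppose that $P$ acts on an $\ell'$-group $K$, and put $C:=\cent_K(P)$. The
Glauberman correspondent $\tht^*\in\Irr(C)$ of a $P$-invariant $\tht\in\Irr(K)$
is the unique constituent of $\tht_C$ with multiplicity prime to $\ell$. If
$x\in P$ has $\cent_K(x)=C$, then by \cite[Thms~13.6, 13.14]{Is76} the canonical
extension $\tht_0$ of $\tht$ to $KP$ satisfies
\begin{equation}   \label{eq:Glau}
 \tht_0(cx)=\eps_x\tht^*(c)\qquad(c\in C)
\end{equation}
for a sign $\eps_x$. We need a sign that does not depend on $x$. For $\ell=2$ we
obtain it by adapting Glauberman's argument with exceptional characters.

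\begin{lem}   \label{lem:sign}
 Let $\Pi$ be a non-empty set of elements $x\in P$ with $\cent_K(x)=C$. Then
 $\tht$ has an extension $\hat\tht$ to $KP$ for which there is a sign $\eps$ with
 $\hat\tht(cx)=\eps\tht^*(c)$ for all $c\in C$ and $x\in\Pi$.
\end{lem}

\begin{proof}
For odd $\ell$ take $\hat\tht=\tht_0$ and use \eqref{eq:cong}. Let $\ell=2$, so
that $K$ is solvable. We show by induction on $|K|$ that for each
$\vhi\in\Irr(C)$ there are $\chi\in\Irr(KP)$ and a sign $\eps$ with
$\chi(cx)=\eps\vhi(c)$ for all $c\in C$ and $x\in\Pi$. This suffices. Indeed,
$\chi$ then has odd degree by \eqref{eq:cong}, so $\chi_K$ is irreducible, and
$(\chi_K)^*=\vhi$ by \eqref{eq:Glau}.

The claim is clear if $K=C$. Otherwise let $M:=[K,P]$, choose a chief factor
$V=M/M_1$ of $KP$, and put $U:=CM_1$. By coprime action, $K=MC$ and
$\cent_V(P)=1$. So $U<K$, and the action of $UP$ on the cosets of $UP$ in $KP$ is
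its action on $V$. Now $V$ is irreducible under $C\times P$. By Schur's lemma,
$P/Q$ is cyclic for $Q:=\cent_P(V)$, and the elements of $P\setminus Q$ act
fixed point freely on $V$. For $x\in\Pi$ we have $\cent_M(x)\le M_1$, so
$x\notin Q$.

An element of $T:=UP\setminus UQ$ acts on $V$ as some $cy$ with $c\in C$ and
$y\in P\setminus Q$. As $y$ is a power of $cy$, it fixes only the trivial coset.
Therefore induction from $UP$ to $KP$ of class functions supported on $T$
preserves their values on $T$ and their scalar products.

Let $\psi\in\Irr(UP)$ be given by the inductive hypothesis, and let $\mu$ be a
linear character of $KP$ with kernel $KQ$. Then $\psi\mu\ne\psi$, as $\psi$ does
not vanish on $\Pi$. So $\Delta:=(\psi(1-\mu))^{KP}$ has norm~2 and degree~0, say
$\Delta=\chi_1-\chi_2$ with $\chi_i\in\Irr(KP)$. Since
$$\langle\Delta,\Delta\mu\rangle
  =\langle\psi-\psi\mu,\psi\mu-\psi\mu^2\rangle<0,$$
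we have $\chi_2=\chi_1\mu$ or $\chi_1=\chi_2\mu$. Thus $\Delta=\pm\chi(1-\mu)$
for some $\chi\in\Irr(KP)$. As $1-\mu$ has no zero on $T$, we get $\chi=\pm\psi$
on $T\supseteq C\Pi$.
\end{proof}

\begin{prop}   \label{prop:length1}
 Suppose that $G=KN$ for a normal $\ell'$-subgroup $K$ and that
 $\Pi(G)\ne\emptyset$. For every $P$-invariant $\tht\in\Irr(K)$ there is a
 bijection $f\colon\Irr(G\mid\tht)\to\Irr(N\mid\tht^*)$ with
 $\chi\approx f(\chi)$ for all $\chi$.
\end{prop}

\begin{proof}
All characters involved have $\ell'$-degree. The Glauberman correspondence is
$N$-equivariant, so by the Clifford correspondence and Lemma~\ref{lem:ind} we may
assume that $\tht$ is $G$-invariant. For $x\in\Pi(G)$ we have
$\cent_K(x)\le K\cap N=C$. Let $\hat\tht$ and $\eps$ be as in
Lemma~\ref{lem:sign}.

By a theorem of Dade (see \cite{Da80,Tu08}), the character triples $(G,K,\tht)$
and $(N,C,\tht^*)$ are isomorphic over the natural isomorphism $G/K\cong N/C$.
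Denote such an isomorphism by $\chi\mapsto\chi'$. It sends $\hat\tht$ to
$\tht^*\times\nu$ for some $\nu\in\Irr(P)$. Let $\chi\in\Irr(G\mid\tht)$ and
write $\chi_{KP}=\hat\tht\beta$ for a character $\beta$ of $P$. Then
$\chi'_{C\times P}=\tht^*\times\nu\beta$, so
$$\chi'(x)=\eps\,\nu(x)\chi(x)\qquad(x\in\Pi(G)).$$
As $\chi(x)\ne0$, it follows that $\nu$ is $N$-invariant on
$P_0:=\langle\Pi(G)\rangle$. Coprime action gives $P_0\cap[P,N]=[P_0,N]$, and
$P/[P,N]$ is a direct factor of $N/[P,N]$. Hence $\nu_{P_0}$ extends to a linear
character $\wt\nu$ of $N$ of $\ell$-power order. Put
$f(\chi):=\chi'\wt\nu^{-1}$.
\end{proof}

\subsection{The reduction}
The following argument follows the pattern of \cite{IMN07} and
\cite[Ch.~10]{Na18}, keeping track of character values.

\begin{thm}   \label{thm:red}
 Assume Theorem~\ref{thm:good}, and suppose that $\Pi(G)\ne\emptyset$. Let $L$ be
 a normal $\ell'$-subgroup of $G$ and let $\tht\in\Irr(L)$ be $P$-invariant. Then
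 there is a bijection $f\colon\Irrl(G\mid\tht)\to\Irrl(LN\mid\tht)$ with
 $\chi\approx f(\chi)$ for all $\chi$.
\end{thm}

\begin{proof}
We use induction on $|G:L|$. By the Clifford correspondence and
Lemma~\ref{lem:ind} we may assume that $\tht$ is $G$-invariant.

\emph{Step 1: We may assume that $L$ is central.} The triple $(G,L,\tht)$ is
isomorphic to a triple $(G^\circ,Z,\la)$ with $Z$ a central $\ell'$-subgroup
\cite[Ch.~5]{Na18}. Write $\vhi\mapsto\vhi^\circ$ for the induced maps on
characters. The subgroup $LP$ corresponds to $Z\times P^\circ$, with an
isomorphism $P\to P^\circ$, $x\mapsto x^\circ$, that maps $\Pi(G)$ into
$\Pi(G^\circ)$. The subgroup $LN$ corresponds to $\norm_{G^\circ}(P^\circ)$.

Choose an extension $\hat\tht$ of $\tht$ to $LP$. Then $\nu:=\hat\tht^\circ$ is
linear. If $\vhi$ is a character of $G$ or of $LN$ above $\tht$, then
$\vhi_{LP}=\hat\tht\beta$ and $\vhi^\circ_{ZP^\circ}=\nu\beta$ for a character
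$\beta$ of $P$. So
$$\vhi(x)=\hat\tht(x)\,\nu(x^\circ)^{-1}\,\vhi^\circ(x^\circ)\qquad(x\in P),$$
with a factor independent of $\vhi$. It is thus enough to treat
$(G^\circ,Z,\la)$.

\emph{Step 2: We may assume that $L=\Op_{\ell'}(G)$.} Suppose that
$K:=\Op_{\ell'}(G)>L$. Each character in $\Irrl(G\mid\tht)$ or
$\Irrl(KN\mid\tht)$ lies above a unique $N$-orbit of $P$-invariant characters
$\vhi\in\Irr(K\mid\tht)$. Induction and Proposition~\ref{prop:length1} give
bijections
$$\Irrl(G\mid\vhi)\to\Irrl(KN\mid\vhi)\to\Irr(N\mid\vhi^*)$$
respecting $\approx$. The $\vhi^*$ run over the $N$-orbits on
$\Irr(\cent_K(P)\mid\tht)$, so these bijections combine to the required one.

\emph{Step 3: The components.} By a well-known consequence of the classification
\cite[Thm~2.1]{KS95}, the group $\Op^{\ell'}(G/L)$ is a direct product of an
abelian $\ell$-group and of non-abelian simple groups $S_1,\dots,S_m$. Let
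$E=E_1\cdots E_m$ be the product of the corresponding components of $G$. Then
$\Z(E)\le L$ and $P=R\times Q$, where $R=\Op_\ell(G)$ centralises $E$ and
$Q=P\cap E$. Hence $N=\norm_G(Q)$ and $G=EN$. Each $x\in\Pi(G)$ has the form
$rx_1\cdots x_m$ with $r\in R$ and $x_i\in Q\cap E_i$ picky in $E_i$. So all
$S_i$ are good.

Let $X_i$ be the universal $\ell'$-covering group of $S_i$, and let $N_0$ be a
complement to $P$ in $N$. Consider an $N_0$-orbit of components, say
$E_1,\dots,E_k$. The stabiliser of $E_1$ in $N_0$ induces an $\ell'$-group $A$ of
automorphisms of $X_1$. After identifying $X_1,\dots,X_k$ by a transversal, $N_0$
acts on $X_1\times\dots\times X_k$ as a subgroup of $A\wr\fS_k$. Use the
bijection from Definition~\ref{def:good} for $A$ on each of these factors, and
take the product over all components.

The relation $\ge_c$ passes to direct products, wreath products, subgroups and
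central quotients, and by the Butterfly Theorem it depends only on the
automorphisms induced; see \cite[Ch.~10]{Na18} or \cite[\S2]{Sp18}. As $P$
induces inner automorphisms on $E$, the product bijection descends to an
$N$-equivariant bijection $\Om\colon\Irrl(E)\to\Irr(E\cap N)$ with
$$(G_\vhi,E,\vhi)\ge_c(N_\vhi,E\cap N,\Om(\vhi))\qquad(\vhi\in\Irrl(E)).$$
By construction there is a sign $\eps_\vhi$ with $\vhi(y)=\eps_\vhi\Om(\vhi)(y)$
for all $y=x_1\cdots x_m$ as above.

Let $\cP,\cP'$ realise this relation, and let $\zeta(c)$ be their common scalar
at $c\in\cent_G(E)$. Then $\tr(\cQ\otimes\cP)\mapsto\tr(\cQ\otimes\cP')$ is a
bijection $\Irr(G_\vhi\mid\vhi)\to\Irr(N_\vhi\mid\Om(\vhi))$, where $\cQ$ runs
over the irreducible projective representations of $G_\vhi/E$ with the inverse
factor set. At $cy$, with $c\in\cent_G(E)$ and $y\in E\cap N$, corresponding
characters take the values
$$\zeta(c)\tr\cQ(c)\,\vhi(y)\qquad\text{and}\qquad
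  \zeta(c)\tr\cQ(c)\,\Om(\vhi)(y).$$
Taking $c\in L$ and $y=1$ shows that they lie above the same character of $L$ and
that their degrees have the same $\ell$-part. Taking $c\in R$ shows that they are
related by $\approx$. Now induce to $G$ and to $N=LN$, apply Lemma~\ref{lem:ind},
and let $\vhi$ run over the $N$-orbits on $\Irrl(E)$.
\end{proof}

\section{Groups of Lie type in non-defining characteristic}   \label{sec:Lie}

\subsection{The setting}   \label{subsec:setting}
Our general reference is \cite{GM20}. Let $\bG$ be simple of simply connected
type in characteristic $p$, with a Frobenius map $F$ defining an
$\FF_q$-structure, such that $G=\bG^F$ is quasi-simple. Let $\ell\ne p$ be an odd
prime for which $P$ is abelian and non-cyclic, and let $d$ be the order of $q$
modulo $\ell$. By \cite[\S2]{Ma14}, $P$ lies in a Sylow $d$-torus $\bS$, and
$N=\norm_G(\bS)$. Put $\bL:=\cent_\bG(\bS)$, $L:=\bL^F$ and $W:=N/L$. We also
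allow $G=\tw2F_4(2^{2f+1})$ with $f\ge1$ and $\ell\ge5$. The same facts hold
there, with $\Phi_d$ replaced by a cyclotomic polynomial over $\QQ(\sqrt2)$
\cite[\S5]{Ma14}.

For $\ell\ge5$ the next lemma is contained in \cite[\S5]{Ma25}.

\begin{lem}   \label{lem:cent}
 If $G\ne\SL_4(2)$ and $x\in\Pi(G)$, then $\cent_\bG(x)=\bL$.
\end{lem}

\begin{proof}
The group $\cent_\bG(x)$ is connected reductive and contains $\bL$. If it is
larger, then $\bS$ is not central in it. So it has a minimal $F$-stable connected
normal semisimple subgroup $\bK$ whose order polynomial is divisible by $\Phi_d$.
As $x$ is picky, $\bK^F$ has a non-trivial normal abelian Sylow $\ell$-subgroup.
A non-abelian composition factor of $\bK^F$ would have order divisible by $\ell$,
so $\bK^F$ is solvable. In our setting this forces $\bK^F\cong\SL_2(2)$, $q=2$
and $\ell=3$. Since $P$ is abelian and non-cyclic, $G$ is then $\SL_4(2)$ or
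$\SL_5(2)$. The elements of order~3 in $\SL_5(2)$ have centralisers
$3\times\fA_5$ and $3\times\SL_3(2)$, so they are not picky.
\end{proof}

For such $x$ the Curtis type formula \cite[Cor.~3.3.13]{GM20} gives, as in
\cite[\S2.3]{MS25},
\begin{equation}   \label{eq:Curtis}
 \chi(x)={}^*\!R_\bL^\bG(\chi)(x).
\end{equation}

Now let $F$ be a Frobenius map and $G\ne\Sp_4(2^f)$. Choose a regular embedding
$\bG\le\wt\bG$ and put $\wt G=\wt\bG^F$, $\wt\bL=\cent_{\wt\bG}(\bS)$,
$\wt L=\wt\bL^F$ and $\wt N=\norm_{\wt G}(\bS)$. We recall the McKay bijection
for $\wt G$ from \cite[\S7]{Ma07}, \cite[\S4]{CS13} and \cite[\S6]{CS17a}.

For semisimple $s\in\wt\bL^{*F}$ put $\bH=\cent_{\wt\bG^*}(s)$ and
$\bM=\cent_{\wt\bL^*}(s)$, a minimal $d$-split Levi subgroup of $\bH$. Duality
identifies $W_s:=\norm_{\bH^F}(\bM)/\bM^F$ with the stabiliser in $W$ of the
Lusztig series $\cE(\wt L,s)$. For a unipotent character $\la$ of $\bM^F$ let
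$W_{s,\la}$ be its stabiliser in $W_s$, and let $\xi_{s,\la}\in\cE(\wt L,s)$ be
its Jordan correspondent. The sets $\Irr(\wt G\mid\Irrl(G))$ and $\Irr(\wt N)$
are both labelled by the conjugacy classes of triples $(s,\la,\eta)$ with
$\eta\in\Irr(W_{s,\la})$, in the following way.
\begin{enumerate}[\rm(i)]
 \item The character $\chi_{s,\la,\eta}\in\cE(\wt G,s)$ has Jordan correspondent
  the unipotent character $\rho$ labelled by $\eta$ in the $d$-Harish-Chandra
  series of $(\bM,\la)$. By \cite[Thm~3.2]{BMM93},
  $${}^*\!R_\bM^\bH(\rho)=\pm\eta(1)\sum_{w\in W_s/W_{s,\la}}{}^w\!\la.$$
 \item The character $\psi_{s,\la,\eta}\in\Irr(\wt N)$ lies above $\xi_{s,\la}$
  and has degree $|W:W_{s,\la}|\,\xi_{s,\la}(1)\,\eta(1)$.
\end{enumerate}

\begin{thm}[Cabanes--Sp\"ath]   \label{thm:CS}
 The characters of $G$ and of $N$ extend to their inertia groups in $\wt G$ and
 $\wt N$. The labelling can be chosen so that
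 $\wt\Om\colon\chi_{s,\la,\eta}\mapsto\psi_{s,\la,\eta}$ has these properties:
 \begin{enumerate}[\rm(a)]
  \item $\wt\Om$ commutes with multiplication by $\Irr(\wt G/G)$;
  \item there is a bijection $\Om\colon\Irrl(G)\to\Irr(N)$, admissible for every
   $A$, such that $\Om(\chi)$ lies below $\wt\Om(\wt\chi)$ whenever $\wt\chi$
   lies above $\chi$.
 \end{enumerate}
\end{thm}

This is the form in which the inductive McKay condition was verified for these
groups. Extendibility for $G\unlhd\wt G$ is due to Lusztig. Condition~B$(d)$ of
\cite[\S2]{CS19} gives the local extendibility and an equivariant $\wt\Om$
with~(a). Given Conditions A$(\infty)$ and A$(d)$, the map $\Om$ is the one
constructed from $\wt\Om$ in the proof of \cite[Thm~2.12]{Sp12}. The three
conditions are established in \cite{MS16,CS17a,CS17b,CS19,Sp23,CS24}; see the
account in \cite[\S1]{CS24}. The types with trivial centre and cyclic outer
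automorphism group, where $\wt G=G$ and $\Om=\wt\Om$, are treated in \cite{CS13}.

\subsection{Comparing the global and local values}
The value at a semisimple element depends only on scalar products with
Deligne--Lusztig characters, and every Jordan decomposition preserves these up to
a known sign. This is why the hypotheses of \cite[Prop.~2.13]{MS25} can be
avoided.

\begin{prop}   \label{prop:value}
 If $x\in P$ and $\cent_\bG(x)=\bL$, then
 $\chi_{s,\la,\eta}(x)=\pm\psi_{s,\la,\eta}(x)$.
\end{prop}

\begin{proof}
We drop the tildes, so $\bG$ has connected centre. Write $\chi$, $\psi$ and $\xi$
for $\chi_{s,\la,\eta}$, $\psi_{s,\la,\eta}$ and $\xi_{s,\la}$. All characters in
$\cE(L,s)$ lie above the same linear character $\mu$ of $P\le\Z(L)$
\cite[Lemma~2.2]{Ma07}. Put $\omega:=|W|^{-1}\sum_{w\in W}\mu^w(x)$. By
Clifford's theorem, $\psi(x)=\psi(1)\,\omega$.

Let $u$ be the projection of ${}^*\!R_\bL^\bG(\chi)$ onto the space of uniform
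functions of $L$. Characteristic functions of semisimple classes are uniform, so
$\chi(x)=u(x)$ by \eqref{eq:Curtis}. The function $u$ is determined by the
equations
$$\langle u,R_{\bT^*}^\bL(t)\rangle=\langle\chi,R_{\bT^*}^\bG(t)\rangle,$$
for all $F$-stable maximal tori $\bT^*\le\bL^*$ and all $t\in\bT^{*F}$. In
particular $u$ is $N$-invariant.

Write $u=\sum_tu_t$ according to the Lusztig series of $L$. If $u_t\ne0$, then
$t$ is $\bG^{*F}$-conjugate to $s$. Since Sylow $d$-tori of $\bH$ are
$\bH^F$-conjugate, $t$ is even conjugate to $s$ under the normaliser of $\bL^*$.
So the non-zero $u_t$ are $W$-conjugates of $u_s$, and
\begin{equation}   \label{eq:u}
 \chi(x)=|W:W_s|\,u_s(1)\,\omega.
\end{equation}

Let $\bT^*$ be an $F$-stable maximal torus of $\bM$. We apply the defining
property of Jordan decomposition \cite[Thm~2.6.22]{GM20} in $\bG$, then~(i), and
then the same property in $\bL$. This gives
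\begin{align*}
 \langle u_s,R_{\bT^*}^\bL(s)\rangle
 &=\pm\langle\rho,R_{\bT^*}^\bH(1)\rangle
  =\pm\langle{}^*\!R_\bM^\bH(\rho),R_{\bT^*}^\bM(1)\rangle\\
 &=\pm\eta(1)\sum_{w\in W_s/W_{s,\la}}
   \langle\xi_{s,{}^w\!\la},R_{\bT^*}^\bL(s)\rangle,
\end{align*}
with signs independent of $\bT^*$. So $u_s$ is the uniform projection of
$\pm\eta(1)\sum_w\xi_{s,{}^w\!\la}$. Uniform projection preserves degrees, and
all $\xi_{s,{}^w\!\la}$ have degree $\xi(1)$. Hence
$u_s(1)=\pm|W_s:W_{s,\la}|\,\xi(1)\,\eta(1)$. Now \eqref{eq:u} and~(ii) give
$\chi(x)=\pm\psi(1)\,\omega=\pm\psi(x)$.
\end{proof}

\begin{prop}   \label{prop:Lie}
 Let $G\ne\SL_4(2)$ be as in Section~\ref{subsec:setting}, with $F$ a Frobenius
 map and $G\ne\Sp_4(2^f)$. Then the bijection $\Om$ of Theorem~\ref{thm:CS}
 satisfies $\chi\approx\Om(\chi)$ for all $\chi\in\Irrl(G)$.
\end{prop}

\begin{proof}
Let $\wt\chi$ lie above $\chi$ and put $\wt\psi=\wt\Om(\wt\chi)$. By
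extendibility, $\wt\chi_G$ and $\wt\psi_N$ are multiplicity free. Their numbers
of constituents are therefore the orders of the stabilisers of $\wt\chi$ and
$\wt\psi$ in $\Irr(\wt G/G)=\Irr(\wt N/N)$. By Theorem~\ref{thm:CS}(a) the two
numbers are equal, say to $r$.

By Lang's theorem $\wt G=G\wt L$ and $\wt N=N\wt L$, and $\wt L$ centralises $P$.
So all constituents of $\wt\chi_G$ agree on $P$, and so do all constituents of
$\wt\psi_N$. For $x\in\Pi(G)$, Lemma~\ref{lem:cent} and
Proposition~\ref{prop:value} now give
\[\chi(x)=\wt\chi(x)/r=\pm\wt\psi(x)/r=\pm\Om(\chi)(x).\qedhere\]
\end{proof}

\subsection{The groups $\Sp_4(2^f)$ and $\tw2F_4(2^{2f+1})$}

\begin{prop}   \label{prop:rank2}
 In the setting of Section~\ref{subsec:setting}, the groups $\Sp_4(2^f)$,
 $f\ge2$, and $\tw2F_4(2^{2f+1})$, $f\ge1$, are good.
\end{prop}

\begin{proof}
These groups have trivial Schur multiplier and cyclic outer automorphism group.
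Moreover $\bL$ is a maximal torus and $|L|$ is odd. For $\tht\in\Irr(L)$ let
$\cG_\tht$ be the set of constituents of $R_\bL^\bG(\tht)$, and put
$\cN_\tht=\Irr(N\mid\tht)$. As $\tht$ runs over the $W$-orbits, these sets
partition $\Irrl(G)$ and $\Irr(N)$. Both are labelled by $\Irr(W_\tht)$, and the
character $\chi\in\cG_\tht$ labelled by $\eta$ has multiplicity $\pm\eta(1)$ in
$R_\bL^\bG(\tht)$; see \cite[Thms~7.8, 8.5]{Ma07} and \cite{Sp09}. For picky $x$,
Lemma~\ref{lem:cent} and \eqref{eq:Curtis} give
$$\chi(x)=\pm\eta(1)\sum_{w\in W/W_\tht}{}^w\tht(x).$$
Up to sign this is the value of the character in $\cN_\tht$ labelled by $\eta$.
So we only need bijections $\cG_\tht\to\cN_\tht$ that preserve $\eta(1)$ and are
equivariant under the stabiliser of the $W$-orbit of $\tht$.

Let $G=\Sp_4(2^f)$. If $\tht\ne1$, then $|W_\tht|\le2$. The members of $\cG_\tht$
have distinct degrees, and the extensions of $\tht$ to $N_\tht$ have distinct
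orders. So the stabiliser fixes everything. If $\tht=1$, then $W$ is dihedral of
order~8. The exceptional graph automorphism generates $\Out(G)$. It swaps two
characters of multiplicity $\pm1$ in $\cG_1$ and fixes the others
\cite[Thm~4.5.11]{GM20}. It interchanges the two classes of reflections of $W$,
so it swaps two linear characters in $\cN_1$ and fixes the others.

Let $G=\tw2F_4(2^{2f+1})$. As $|\Out(G)|$ is odd, it suffices to see that the
stabiliser has no orbit of length greater than~2 on $\cG_\tht$ or $\cN_\tht$.
Centralisers of non-trivial semisimple elements are tori or have semisimple type
$A_1$, $\tw2A_2$ or $\tw2B_2$. So if $\tht\ne1$, at most two members of
$\cG_\tht$ have the same degree, and $W_\tht$ is one of $1$, $C_2$, $C_4$ and
$\fS_3$. For $C_2$ and $C_4$, at most two extensions of $\tht$ have the same
order. For $\fS_3$, at most two members of $\cN_\tht$ have the same degree. If
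$\tht=1$, the unipotent characters are invariant \cite[Thm~4.5.11]{GM20}. Here
$W$ is dihedral of order~16 or one of the reflection groups $G_8$ and $G_{12}$
\cite[Tab.~2]{Ma14}. In each case $\Out(W)$ is a 2-group, so $\Irr(W)$ is fixed
pointwise as well.
\end{proof}

\section{Trivial intersection Sylow subgroups}   \label{sec:TI}

Keep the notation of Definition~\ref{def:good}. Put $Y:=X\rtimes A$ and
$P^\#:=P\setminus\{1\}$. Note that $\cent_Y(X)$ is an $\ell'$-subgroup of
$N\rtimes A$.

\subsection{Comparing character triples}
Let $\cent_Y(X)\le V\le Y$, let $B=VX/X$, and let $\vhi\in\Irr(V\cap X)$ be
$V$-invariant. A projective representation of $V$ associated with $\vhi$ has a
factor set $\alpha\in Z^2(B,\CC^\times)$, and it takes scalar values $\zeta(c)$
at the elements $c\in\cent_Y(X)$. The pair $(\alpha,\zeta)$ is unique up to
multiplication by pairs $(\partial\mu,\mu|_{\cent_Y(X)})$, where
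$\mu\colon B\to\CC^\times$ is a function with $\mu(1)=1$. Let $[\vhi]$ denote its
class, an element of an abelian group that depends only on $B$.

For $\chi\in\Irr(X)$ we take $V=X\rtimes A_\chi$, and for $\psi\in\Irr(N)$ we
take $V=N\rtimes A_\psi$. Then $\chi\sim\psi$ says precisely that
$A_\chi=A_\psi$ and $[\chi]=[\psi]$. In this way $\sim$ extends to an equivalence
relation on $\Irr(X)\sqcup\Irr(N)$.

\begin{lem}   \label{lem:cancel}
 Let $\Om\colon\cG\to\cN$ and $\Om_1\colon\cG_1\to\cN_1$ be admissible, with
 $\cG_1\subseteq\cG$ and $\cN_1\subseteq\cN$. Then $\Om_1$ extends to an
 admissible bijection $\cG\to\cN$. If $\Om$ and $\Om_1$ respect Brauer
 correspondence of blocks, then so does the extension.
\end{lem}

\begin{proof}
Send $\chi\in\cG\setminus\cG_1$ to the first of the characters
$(\Om\Om_1^{-1})^i\Om(\chi)$, $i\ge0$, that lies outside $\cN_1$.
\end{proof}

\begin{lem}   \label{lem:TI}
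 Suppose that $\cent_X(x)=C:=\cent_X(P)$ for all $x\in P^\#$, and write
 $C=P\times D$. Let $\tht\in\Irr(D)$ and $1\ne\la\in\Irr(P)$. Then
 $\psi:=(\tht\times\la)^N$ is irreducible. If $\chi\in\Irr(X)\sqcup\Irr(N)$
 satisfies
 $$A_\chi=A_\psi\quad\text{and}\quad
   \langle\chi_C,\tht\times(\la-1)\rangle=\pm1,$$
 then $\chi\sim\psi$. The second condition holds if $\chi=\pm\psi$ on
 $P^\#\times D$.
\end{lem}

\begin{proof}
The group $N/C$ acts freely on $P^\#$, hence on $\Irr(P)\setminus\{1\}$. So
$\psi$ is irreducible and $\langle\psi_C,\tht\times(\la-1)\rangle=1$. The last
assertion follows, since $\tht\times(\la-1)$ vanishes on $D$.

Let $V$ be the stabiliser of $\tht\times\la$ in $N\rtimes A_\psi$. Then
$V\cap X=C$, and $V$ maps onto $A_\psi$. As $P$ is a normal Sylow subgroup of
$V$, the character $\la$ extends to a linear character of $V$ of $\ell$-power
order. This extension is trivial on $D$ and on $\cent_Y(X)$, so
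$[\tht\times\la]=[\tht\times1]$.

Let $\vhi$ be $\tht\times\la$ or $\tht\times1$, and put
$m=\langle\chi_C,\vhi\rangle$. Let $\cP$ and $\cP'$ be projective
representations associated with $\chi$ and $\vhi$. Then
$h\mapsto\cP(v)h\cP'(v)^{-1}$, for $v\in V$, defines a projective representation
of $V/C$ on the $m$-dimensional space of $C$-homomorphisms from $\vhi$ to $\chi$.
Its factor set and its scalars on $\cent_Y(X)$ represent $[\chi][\vhi]^{-1}$.
Taking determinants gives $([\chi][\vhi]^{-1})^m=1$. The two values of $m$ differ
by~1, so $[\chi]=[\tht\times\la]$. The same applies to $\psi$ in place of $\chi$.
\end{proof}

\subsection{Three applications}

\begin{prop}   \label{prop:cyclic}
 If $P$ is cyclic, then $S$ is good.
\end{prop}

\begin{proof}
Here $\ell$ is odd, and $P$ is a trivial intersection subgroup by Blau's theorem
\cite{Bl85}. So the hypothesis of Lemma~\ref{lem:TI} holds. Let $B$ be a block of
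$X$ with defect group $P$, and $b$ its Brauer correspondent in $N$. Then
$\Irr(b)=\Irr(N\mid\tht)$ for some $\tht\in\Irr(D)$. Put $e=|N_\tht:C|$ and
$m=(|P|-1)/e$. The set $\Irr(b)$ consists of $m$ characters
$\psi_\la=(\tht\times\la)^N$ with $\la\ne1$, and of $e$ characters that agree on
$C$ with $\sigma:=\sum_{n\in N/N_\tht}{}^n\tht\times1$.

By Dade's theorem \cite[Thm~68.1]{Do71}, $\Irr(B)$ consists of $m$ characters
$\chi_\la$ that agree with $\pm\psi_\la$ on $P^\#\times D$, and of $e$ characters
that agree there with $\pm\sigma$. The signs in Dade's formulae may depend on the
order of the $\ell$-part, but here they do not, by \eqref{eq:cong}.

On $P^\#\times D$ the $\psi_\la$ are linearly independent and have sum $-\sigma$.
So if $m=1$, all characters of $B$ and $b$ are related by $\approx$. If $m>1$,
then $\chi_\la$ is the only character of $B$ agreeing with $\pm\psi_\la$ on
$P^\#\times D$. Therefore the map $\chi_\la\mapsto\psi_\la$, taken over all
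blocks with $m>1$, is $A$-equivariant. It is admissible by Lemma~\ref{lem:TI}.

Koshitani and Sp\"ath \cite{KS16} proved the inductive Alperin--McKay condition
for blocks with cyclic defect groups, with respect to the normaliser of the
defect group. So there is an admissible bijection $\Irrl(X)\to\Irr(N)$ that
respects Brauer correspondence. By Lemma~\ref{lem:cancel} we may assume that it
maps $\chi_\la$ to $\psi_\la$ whenever $m>1$. It then respects $\approx$.
\end{proof}

\begin{prop}   \label{prop:SL2}
 The group $S=\PSL_2(q)$, with $q=\ell^f$ and $f\ge2$, is good.
\end{prop}

\begin{proof}
Here $X=\SL_2(q)$, also for $q=4$ and $q=9$, and $N$ is a Borel subgroup. The
hypothesis of Lemma~\ref{lem:TI} holds with $D=\Z(X)$. We use the character
tables in \cite[\S38]{Do71}. If $q$ is even, every character in $\Irrl(X)$ or
$\Irr(N)$ is constant on $P^\#$ with value $\pm1$, so Theorem~\ref{thm:iMK}
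suffices.

If $q$ is odd, the same holds with four exceptions on each side. For $N$ these
are the characters $(\tht\times\la)^N$, whose values on $P^\#$ are
$(-1\pm\sqrt{q^*})/2$ with $q^*=(-1)^{(q-1)/2}q$. For $X$ they are the characters
of degree $(q\pm1)/2$. Each of the former agrees on $P^\#\times D$, up to sign,
with exactly one of the latter. This matching is equivariant, hence admissible by
Lemma~\ref{lem:TI}. Extend it by Theorem~\ref{thm:iMK} and
Lemma~\ref{lem:cancel}.
\end{proof}

\begin{prop}   \label{prop:L34}
 The group $S=\PSL_3(4)$ is good for $\ell=3$.
\end{prop}

\begin{proof}
Put $Z=\Z(X)$. By \cite{Atl}, $N/Z$ is the Frobenius group $3^2{:}Q_8$, the set
$P^\#$ is a single $N$-class, and $\cent_X(x)=P\times Z$ for $x\in P^\#$. Fix
$\tht\in\Irr(Z)$. As $Q_8$ has trivial Schur multiplier, $\Irr(N\mid\tht)$
consists of five characters of $N/P$, of degrees $1,1,1,1,2$, and the character
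$\psi=(\tht\times\la)^N$, of value $-1$ on $P^\#$.

Let $\Om$ be as in Theorem~\ref{thm:iMK}. Then $\Irr_{3'}(X\mid\tht)$ has six
elements. The character values at $x$ are integers, and
$\sum_{\chi\in\Irr(X\mid\tht)}\chi(x)^2=9$. By \eqref{eq:cong}, five of these six
characters take a value $\pm1$ at $x$, and one, say $\chi_0$, takes a value
$\pm2$. Let $\psi_0\in\Irr(N\mid\tht)$ be the character of degree~2. Each of
$\chi_0$, $\psi_0$ and $\psi$ has stabiliser $A_\tht$.

We claim that $\chi_0\sim\psi_0$. This is clear if $\Om(\chi_0)=\psi_0$.
Otherwise $\psi_1:=\Om(\chi_0)$ and $\chi_1:=\Om^{-1}(\psi_0)$ have stabiliser
$A_\tht$ and a constant value $\pm1$ on $P^\#$. Their scalar products with
$\tht\times(\la-1)$ are thus $\pm1$, and Lemma~\ref{lem:TI} gives
$$\chi_0\sim\psi_1\sim\psi\sim\chi_1\sim\psi_0.$$
So the map $\chi_0\mapsto\psi_0$, taken over all $\tht$, is admissible. Extend it
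by Lemma~\ref{lem:cancel}.
\end{proof}

\section{Alternating groups and their covering groups}   \label{sec:alt}

\begin{prop}   \label{prop:alt}
 Let $\ell$ be odd and $n\ge7$. If $\fA_n$ has non-cyclic abelian Sylow
 $\ell$-subgroups, then it is good.
\end{prop}

We have $n=a\ell+r$ with $2\le a<\ell$ and $0\le r<\ell$. The group $X=2.\fA_n$
has index~2 in a Schur cover $\wt X$ of $\fS_n$. The normaliser
$\wt N=\norm_{\wt X}(P)$ is the preimage of $(K\wr\fS_a)\times\fS_r$, where
$K=C_\ell\rtimes C_{\ell-1}$. An element of $P$ that moves fewer than $a\ell$
points is centralised by a subgroup $\fA_k$ with $k\ge\max(\ell,4)$, so it is not
picky. The other elements of $P$ form one $\wt N$-class, represented by $x$, say.
Since $\cent_{\wt N}(x)$ contains an odd element, they also form one $N$-class.

For an irreducible character $\chi$ of $\wt X$ or $\wt N$, the value $\chi(x)$ is
an integer. Put
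$$w(\chi):=\begin{cases}|\chi(x)|&\text{if }\chi\sgn=\chi,\\
  \sqrt2\,|\chi(x)|&\text{otherwise.}\end{cases}$$
In the first case $\chi$ restricts to $X$ (or $N$) as a sum of two characters,
which are swapped by the outer automorphism and both take the value $\chi(x)/2$.
In the second case $\chi$ and $\chi\sgn$ restrict to the same invariant
irreducible character. A non-zero value $w(\chi)$ determines both $|\chi(x)|$ and
the case. As $|\Out(\fA_n)|=2$, Proposition~\ref{prop:alt} follows from
\eqref{eq:cong} and the next lemma.

\begin{lem}   \label{lem:alt}
 The non-zero numbers $w(\chi)$, with $\chi$ running over the
 $\langle\sgn\rangle$-orbits of irreducible characters, form the same multiset
 for $\wt X$ and for $\wt N$. This holds separately for spin and for non-spin
 characters.
\end{lem}

For non-spin characters, compare \cite{MM25}. The labelling of the local spin
characters goes back to Michler and Olsson \cite{MO90}, and the Clifford algebra
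argument below is a variant of Sergeev's.

\begin{proof}
Let $f^\la$ be the number of standard tableaux of shape $\la$. For a strict
partition $\la$ with $l(\la)$ parts, let $g_\la$ be the number of standard
shifted tableaux, and put $w_\la:=2^{(|\la|-l(\la))/2}g_\la$. By Schur's degree
formula, $w_\la$ is the degree of the spin character labelled by $\la$,
multiplied by $\sqrt2$ if that character is not $\sgn$-stable.

\emph{Non-spin characters.} By the Murnaghan--Nakayama rule \cite[\S2.7]{JK81},
$\chi^\la(x)\ne0$ if and only if the $\ell$-core $\kappa$ of $\la$ has size $r$.
If $(\la^1,\dots,\la^\ell)$ is the $\ell$-quotient and $a_i=|\la^i|$, then
$$|\chi^\la(x)|=f^\kappa\binom{a}{a_1,\dots,a_\ell}\prod_if^{\la^i}.$$
The group $K$ has $\ell$ irreducible characters, each constant with value $\pm1$
on $C_\ell\setminus\{1\}$. So the irreducible characters of
$(K\wr\fS_a)\times\fS_r$ have the same labels and the same absolute values at
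$x$. On both sides, multiplication by $\sgn$ transposes $\kappa$ and all $\la^i$,
and permutes the $\ell$ indices by an involution with exactly one fixed point.
This proves the claim for these characters.

\emph{Spin characters of $\wt X$.} Put $h=(\ell-1)/2$. We use Morris's recursion
formula and $\ell$-bar quotients \cite{MO88}. In the normalisation $w$, removing
an $\ell$-bar contributes a factor $\pm\sqrt2$, unless the bar is a whole part of
length $\ell$, when it contributes $\pm1$. The product of the signs does not
depend on the order of removal.

The strict partitions $\la$ of $n$ from which $a$ bars can be removed correspond
to their bar cores $\kappa$ and bar quotients $(\la^0;\la^1,\dots,\la^h)$. Here
$\kappa$ is any strict partition of $r$, the partition $\la^0$ is strict, and the
sizes $a_i=|\la^i|$ add up to $a$. There are
$\binom{a}{a_0,\dots,a_h}g_{\la^0}\prod_{i\ge1}f^{\la^i}$ ways of removing the
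bars, and in each of them exactly $l(\la^0)$ bars are whole parts. So the
non-zero values of $w$ are
\begin{equation}   \label{eq:spin}
 w_\kappa\,w_{\la^0}\,2^{(a-a_0)/2}\binom{a}{a_0,\dots,a_h}\prod_{i=1}^hf^{\la^i}.
\end{equation}

\emph{Spin characters of $\wt N$.} Let $\psi$ lie above a character $\mu$ of
$P=C_\ell^a$ with exactly $a_0$ non-trivial components, and put $b=a-a_0$. The
stabiliser of $\mu$ is $P\rtimes\wt I$, where $\wt I$ is the preimage of
$$I=\fS_{a_0}\times(C_{\ell-1}\wr\fS_b)\times\fS_r.$$
By Clifford theory $\psi$ corresponds to a spin character $\beta$ of $\wt I$,
compatibly with $\sgn$, and $|\psi(x)|=\binom a{a_0}\beta(1)$. Thus
$w(\psi)=\binom a{a_0}\sqrt\delta$, where $\delta$ is the dimension of the
minimal graded ideal belonging to $\beta$ in the twisted group algebra of $I$,
graded by $\sgn$.

Odd elements with disjoint supports anticommute in $\wt X$. So this algebra is
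the graded tensor product of the algebras of the three factors of $I$, and
$\delta$ is multiplicative. The transpositions of $\fS_{a_0}$ act as odd
permutations. Hence the first and third factors contribute the numbers
$w_{\la^0}$ and $w_\kappa$ to $\sqrt\delta$. To arrive at \eqref{eq:spin}, we
must show that the algebra $\cA$ of the middle factor contributes the numbers
\begin{equation}   \label{eq:wreath}
 2^{b/2}\binom{b}{a_1,\dots,a_h}\prod_{i=1}^hf^{\la^i},
\end{equation}
one for each $h$-tuple of partitions of total size $b$.

Let $t_1,\dots,t_{b-1}\in\cA$ lift the Coxeter generators $s_k$ of $\fS_b$. Let
$c_1\in\cA$ lift a generator of the first factor $C_{\ell-1}$, scaled so that
$c_1^{2h}=1$, and put $c_{k+1}=-t_kc_kt_k^{-1}$. All these elements are odd, and
$$c_ic_j=-c_jc_i\ \ (i\ne j),\qquad t_kc_jt_k^{-1}=-c_{s_k(j)}.$$
The elements $c_j^2$ commute with all $c_i$, are permuted by $\fS_b$, and have
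the $h$th roots of unity as eigenvalues. Let $e$ be the idempotent of a tuple of
eigenvalues in which the $i$th root of unity occupies $a_i$ consecutive places.
The ideal generated by $e$ is a matrix algebra of size $\binom{b}{a_1,\dots,a_h}$
over $e\cA e$, and $\cA$ is the direct sum of these ideals.

The $c_je$ generate a Clifford algebra $\mathcal C$ of dimension $2^b$. For
$s_k\in\fS_{a_1}\times\dots\times\fS_{a_h}$ put $u_k=t_k(c_k-c_{k+1})e$. These
are even units of $e\cA e$ that centralise $\mathcal C$, and $u_ku_j=u_ju_k$ for
$|k-j|>1$. The elements $u_k^2$ and $(u_ku_{k+1})^3$ are even and central in
$\mathcal C$, hence scalars. So after rescaling, the $u_k$ satisfy the Coxeter
relations. Comparing dimensions, we get
$$e\cA e\cong\mathcal C\otimes\CC[\fS_{a_1}\times\dots\times\fS_{a_h}],$$
with the second factor purely even. As $\mathcal C$ is graded simple, this gives
\eqref{eq:wreath}.
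\end{proof}

\section{The remaining groups and the main results}   \label{sec:end}

\subsection{Sporadic groups and the Tits group}

\begin{prop}   \label{prop:spor}
 Let $S$ be sporadic or the Tits group, and let $\ell$ be odd. If $S$ has
 non-cyclic abelian Sylow $\ell$-subgroups and a picky $\ell$-element, then $S$
 is good.
\end{prop}

\begin{proof}
The groups with non-cyclic abelian Sylow $\ell$-subgroups are the following
\cite{Atl}:
\begin{align*}
 \ell=3&:\ M_{11},\ M_{22},\ M_{23},\ HS,\ O'N;\\
 \ell=5&:\ J_2,\ Suz,\ He,\ Fi_{22},\ Fi_{23},\ Fi_{24}',\ \tw2F_4(2)';\\
 \ell=7&:\ Co_1,\ Th,\ B;\\
 \ell=11&:\ M.
\end{align*}
By \cite{Atl} and \cite[Tab.~5.3]{GLS}, the centraliser of an element of order
$\ell$ has a normal Sylow $\ell$-subgroup only for the classes $3A$ of $M_{11}$,
$5A$ of $\tw2F_4(2)'$, and $5C$, $5D$ of $J_2$. In each case the picky elements
are the conjugates of the non-trivial powers of one element $x$.

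Table~\ref{tab} lists the absolute values at $x$ of the characters in $\Irrl(X)$,
read off from \cite{Atl}. They are sorted by whether the character is
$\Aut(X)$-invariant. For $2.J_2$ the row holds for each of the two central
characters. As $|\Out(S)|\le2$, it suffices to check that $N$ gives the same
table, with matching action of outer automorphisms.

\begin{table}[htb]
\caption{Absolute values at a picky element}   \label{tab}
$$\begin{array}{cc|c|l|l}
 X&\ell&N/\Z(X)&\text{invariant}&\text{not invariant}\\ \hline
 M_{11}&3&3^2{:}SD_{16}&1\,(\times6),\ 2\,(\times3)&\text{none}\\
 \tw2F_4(2)'&5&5^2{:}4\fA_4&1\,(\times4),\ 2\,(\times2),\ 3\,(\times2)
   &1\,(\times4),\ 2\,(\times4)\\
 2.J_2&5&5^2{:}D_{12}&1\,(\times4),\ 2\,(\times2)
   &\frac{3\pm\sqrt5}2,\ \sqrt5\pm1\ (\text{each}\times2)
\end{array}$$
\end{table}

In the first two cases $N/P$ is transitive on $\Irr(P)\setminus\{1\}$, with
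stabilisers of order~2. This yields two characters of value $-1$ at $x$. The
others are the characters of $SD_{16}$, of degrees $1^4,2^3$, respectively of
$4\fA_4$, of degrees $1^6,2^6,3^2$. The Sylow normaliser in $\tw2F_4(2)$ is
$5^2{:}4\fS_4$. Here $4\fS_4\cong G_8$ has degrees $1^4,2^6,3^4,4^2$ and cyclic
stabilisers of order~4 on $\Irr(P)\setminus\{1\}$. So the invariant characters of
$N$ are the two of value $-1$ and two of each of the degrees $1$, $2$ and $3$.

For $2.J_2$, the group $D_{12}$ acts on $P$ as the Weyl group of type $G_2$
reduced modulo~5. It has four orbits on $\Irr(P)\setminus\{1\}$, with stabilisers
of order~2. Their sums take the values $-(3\pm\sqrt5)/2$ and $1\pm\sqrt5$ at $x$.
This gives eight characters of $N$ above each central character. By
Theorem~\ref{thm:iMK} there are six more. These are characters of $N/P$ and the
squares of their degrees add up to $12$, so the degrees are $1^4,2^2$. Outer
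automorphisms send $x$ to a conjugate of $x^2$. On both sides they therefore move
the eight characters with irrational value at $x$, and replace that value by its
Galois conjugate. By Theorem~\ref{thm:iMK} again, the remaining six characters of
$N$ are invariant.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
Let $\ell=2$. By Walter's theorem \cite{Wa69}, $S$ is one of $\SL_2(2^f)$,
$\PSL_2(q)$ with $q\equiv\pm3\pmod8$, $\tw2G_2(q)$ and $J_1$. In the last three
cases the involution centralisers are dihedral of order $q\mp1$,
$2\times\PSL_2(q)$ and $2\times\fA_5$. They have a normal Sylow 2-subgroup only
for $\PSL_2(5)\cong\SL_2(4)$. So Proposition~\ref{prop:SL2} applies.

Let $\ell$ be odd. By Proposition~\ref{prop:cyclic} we may assume that $P$ is not
cyclic. Sporadic groups and the Tits group are covered by
Proposition~\ref{prop:spor}, the groups $\fA_n$ with $n\ge7$ by
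Proposition~\ref{prop:alt}, and $\fA_6\cong\PSL_2(9)$ by
Proposition~\ref{prop:SL2}. So let $S=G/\Z(G)$, where $G=\bG^F$ is quasi-simple
and $\bG$ is simply connected in characteristic $p$. If $p=\ell$, then $P$ is
abelian only for $S=\PSL_2(\ell^f)$, which has been dealt with. Let $p\ne\ell$.

Suppose that $\ell$ divides $|\Z(G)|$. Types $E_6$ and $\tw2E_6$ are excluded,
since $W(E_6)$ has non-abelian Sylow 3-subgroups. So $G=\SL_n(\eps q)$, with
$\ell$ dividing $n$ and $q-\eps$. Let $t$ have order $(q-\eps)_\ell$. The element
$\operatorname{diag}(t,t^{-1},1,\dots,1)$ commutes modulo scalars with the
$\ell$-cycle $(1,\dots,\ell)$ only if $n=\ell=(q-\eps)_\ell=3$. In that case all
elements of order~3 in $S$ are conjugate to the image of
$\operatorname{diag}(1,t,t^2)$. Its centraliser is an abelian group of order
$(q-\eps)^2/3$ extended by the 3-cycle, and this has a normal Sylow 3-subgroup
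only if $q-\eps=3$. As $\PSU_3(2)$ is solvable, $S=\PSL_3(4)$, and
Proposition~\ref{prop:L34} applies.

So $\ell\nmid|\Z(G)|$, and $G$ has non-cyclic abelian Sylow $\ell$-subgroups.
This excludes the Suzuki groups and the groups $\tw2G_2(q)$, and for $\tw2F_4$ it
forces $\ell\ge5$. If $S$ has an exceptional Schur multiplier, then either
$S=\SL_4(2)\cong\fA_8$, which has been dealt with, or $\ell\in\{5,7\}$ and $S$ is
one of $\Om_8^+(2)$, $G_2(4)$, $F_4(2)$ and $\tw2E_6(2)$. These four groups have
no picky $\ell$-elements when $P$ is non-cyclic \cite[proof of Prop.~4.8]{MS25}.
In all other cases $X=G$, and Propositions~\ref{prop:Lie} and~\ref{prop:rank2}
complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $P$ contains no picky element, the statement is the McKay Conjecture
\cite{CS24}. Otherwise Theorem~\ref{thm:red} with $L=1$ provides $f$. For picky
$x\in P$ we then have
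$$\sum_{\chi\in\Irrl(G)}|\chi(x)|^2=\sum_{\psi\in\Irr(N)}|\psi(x)|^2
  =|\cent_N(x)|=|\cent_G(x)|.$$
So all other irreducible characters of $G$ vanish at $x$. With \eqref{eq:cong}
this gives $\Irr^x(G)=\Irrl(G)$, as in \cite[Lemma~2.1]{MS25}, and
$\Irr^x(N)=\Irr(N)$. All degrees involved have trivial $\ell$-part, so $f$ has
the properties required by the global Strong Picky Conjecture.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Lie}]
By Theorem~\ref{thm:main} we may assume that $H$ has non-abelian Sylow
$\ell$-subgroups and a picky $\ell$-element. By \cite[Thms~5.9--5.11]{Ma25}, then
$\ell=3$, and the universal covering group of $H$ is one of the finitely many
groups of \cite[Lemma~4.6]{MS25}. For these, \cite[Lemma~4.7]{MS25} proves the
strong form with a bijection that preserves central characters. It descends to
$H$ by \cite[Lemma~2.4]{MS25}.
\end{proof}

\end{document}
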